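\documentclass[12pt]{amsart}
\usepackage[margin=30truemm]{geometry}
\usepackage{amssymb,mathtools}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{orga}{Organization}

\newcommand{\ddb}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\e}{\varepsilon}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\Capa}{\mathrm{Cap}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ip}[1]{\langle#1\rangle}
\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[K\"ahler metrics with scalar curvature less than $n+1$]
{Compactness of K\"ahler metrics with scalar curvature less than $n+1$ on Fano manifolds}
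\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove uniform Sobolev, diameter and partial $C^0$ estimates for all K\"ahler metrics with scalar curvature at most $n+1-\e$ in the anticanonical classes of $n$-dimensional Fano manifolds. No lower curvature bound is assumed, and the number $n+1$ is optimal. The estimates also hold for constant scalar curvature K\"ahler metrics in an explicit open cone of K\"ahler classes, and for weighted constant scalar curvature metrics whose associated soliton weight is positive. As an application, every sequence of extremal Fano $n$-folds with Mabuchi constant less than one subconverges to a $\mathbb Q$-Fano variety with an extremal metric, smoothly on the regular locus.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The link between limits of K\"ahler metrics and limits of algebraic varieties is the partial $C^0$ estimate proposed by Tian \cite{Tia91}. Let $L$ be an ample line bundle on an $n$-dimensional manifold $X$, and let $h$ be a Hermitian metric on $L$ with positive curvature form $\omega$. The Bergman function is
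\begin{equation}
B_k(h):=\sum_j|s_j|^2_{h^k},
\end{equation}
where $(s_j)$ is a basis of $H^0(X,L^k)$ that is orthonormal for $h^k$ and the probability measure proportional to $\omega^n$. A class of metrics satisfies the partial $C^0$ estimate if, for one fixed $k$, the function $B_k(h)$ has a positive lower bound on the whole class.

Donaldson--Sun \cite{DS14} and Tian \cite{Tia13} proved this for K\"ahler-Einstein Fano manifolds. It was extended to K\"ahler-Ricci solitons by Phong--Song--Sturm \cite{PSS15}, to Aubin's continuity path by Sz\'ekelyhidi \cite{Sze16}, and to metrics with a lower Ricci bound and bounded diameter by Liu--Sz\'ekelyhidi \cite{LS22}. These proofs rest on comparison geometry.

For constant scalar curvature K\"ahler (CSCK) metrics and Calabi's extremal metrics, no Ricci bound is available. On surfaces, the Gauss--Bonnet formula bounds the Sobolev constant for K\"ahler classes in the so-called controlled cone. This leads to the compactness theory of Tian--Viaclovsky \cite{TV05} and Chen--LeBrun--Weber \cite{CLW08}; see Zhang--Zhou \cite{ZZ26} for algebraic limits. In higher dimensions, the known results assume a Ricci bound \cite{Don15}, or a bound relative to a fixed background metric \cite{CC21}.

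On the other hand, the \emph{existence} of extremal metrics on Fano manifolds has recently been related to that of solitons. We write $S(\omega)=\tr_\omega\Ric(\omega)$, so that the average of $S$ in $2\pi c_1(X)$ is $n$.

\begin{theorem}[\cite{ALN25,HN24,Nak26}]\label{known}
Let $X$ be an $n$-dimensional Fano manifold.
\begin{enumerate}
\item $X$ admits a Mabuchi soliton if and only if $2\pi c_1(X)$ contains an extremal metric with $S<n+1$.
\item Let $v>0$ and $w$ be normalized weights on the moment polytope such that
\begin{equation}
g(v,w)(x):=v(x)\bigl(1+n+\ip{(\log v)'(x),x}-w(x)\bigr)
\end{equation}
is positive. Then $X$ admits a $g(v,w)$-soliton if and only if $2\pi c_1(X)$ contains a $(v,w)$-CSCK metric in the sense of Lahdili \cite{Lah19}.
\end{enumerate}
\end{theorem}

Part (2) is due to Nakamura \cite{Nak26}, who suggests applying it to moduli of $(v,w)$-CSCK metrics. Theorem \ref{known} does not control the geometry of these metrics as $X$ varies. We show that the inequality $S<n+1$ gives such control by itself, even for metrics that solve no equation. Our results are as follows.

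\subsection{A Myers-type theorem for the scalar curvature}
For $\e\in(0,1]$, let $\mathcal K(n,\e)$ be the class of connected compact K\"ahler manifolds $(X,\omega)$ of dimension $n$ such that
\begin{equation}\label{class}
2\pi c_1(X)-[\omega]\ \text{ is nef}\qquad\text{and}\qquad S(\omega)\leq n+1-\e.
\end{equation}
The first condition makes $X$ Fano, and it holds trivially when $\omega\in2\pi c_1(X)$. Put $\nu:=\omega^n/\int_X\omega^n$, and let $\|\cdot\|_p$ be the norm of $L^p(\nu)$.

\begin{theorem}\label{main}
Fix $p>1$ with $(n-1)p<n$, and put $p':=p/(p-1)$. There are constants $C,\alpha>0$, depending only on $n,\e,p$, such that every $(X,\omega)\in\mathcal K(n,\e)$ has the following properties.
\begin{enumerate}
\item $\bigl\|f-\int_Xf\,d\nu\bigr\|_{2p}\leq C\|\partial f\|_2$ for all $f\in C^\infty(X;\mathbb R)$.
\item $\mathrm{diam}(X,\omega)\leq C$, and $\nu(B(x,r))\geq C^{-1}r^{2p'}$ for all $x\in X$ and $r\leq1$. In particular, $\mathcal K(n,\e)$ is precompact in the Gromov--Hausdorff topology.
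\item $\int_Xe^{-\alpha(\psi-\sup\psi)}d\nu\leq C$ for every $\omega$-psh function $\psi$.
\item There is a K\"ahler metric $\omega'=\omega+\ddb u$ with $|u|\leq C$ and $\Ric(\omega')\geq\alpha\omega'$.
\end{enumerate}
\end{theorem}

The number $n+1$ is optimal in every dimension. Property (1) fails under $S\leq n+1$, and the diameter bound fails under $S\leq n+1+\delta$ for each $\delta>0$ (Proposition \ref{sharp}). For $n=1$, property (1) follows from Bol's isoperimetric inequality \cite{Bol41}.

For a K\"ahler class $\Omega$ on a Fano manifold, let $\lambda(\Omega)$ be the largest $\lambda$ for which $2\pi c_1(X)-\lambda\Omega$ is nef, and let $\overline S(\Omega)$ be the average scalar curvature. The inequality $\overline S(\Omega)<(n+1)\lambda(\Omega)$ defines an open cone containing $c_1(X)$, which also appears in Dervan's stability criterion \cite{Der15}. Rescaling gives an analogue in all dimensions of the Sobolev bound in the controlled cone.

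\begin{corollary}
Let $\omega\in\Omega$ be a CSCK metric on an $n$-dimensional Fano manifold. If $\overline S(\Omega)\leq(n+1-\e)\lambda(\Omega)$, then $\lambda(\Omega)\omega$ satisfies all the estimates of Theorem \ref{main}.
\end{corollary}

The starting point of the proof is the inequality
\begin{equation}\label{intro-key}
\int_X\bigl(n+1-S(\omega)\bigr)e^{-\rho}\,d\nu\leq1
\end{equation}
for the normalized Ricci potential $\rho$ of any metric $\omega\in2\pi c_1(X)$. We obtain it from Futaki's weighted Poincar\'e inequality \cite{Fut88}. Combined with Berndtsson's convexity theorem \cite{Ber15}, it gives a volume--capacity inequality for $\omega$ that involves no background metric. The use of convexity to prove Moser--Trudinger inequalities is due to Berman--Berndtsson \cite{BB22}. We then apply Ko\l odziej's iteration \cite{Kol98}. The idea of deriving Sobolev inequalities from auxiliary Monge-Amp\`ere equations is due to Guo--Phong--Song--Sturm \cite{GPSS23}; see also Guedj--T\^o \cite{GT25}. In those works, an integral bound on the volume form relative to a background is a hypothesis.

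\subsection{Application to the partial $C^0$ estimate}
Our second result is that an upper bound for the scalar curvature can replace the lower Ricci bound in Tian's estimate.

\begin{theorem}\label{partial}
Fix $\lambda>0$. There are $k\in\mathbb N$ and $C>0$, depending only on $n,\e,\lambda$, with the following property. Let $(X,\omega)\in\mathcal K(n,\e)$, and let $(L,h)$ be a Hermitian line bundle with curvature form $\omega/\lambda$. Then $L^k$ is very ample and
\begin{equation}
C^{-1}\leq B_k(h)\leq C.
\end{equation}
Every sequence of such manifolds, embedded by orthonormal bases of $H^0(X,L^k)$, has a subsequence converging to a normal projective variety $X_\infty$. If $L=K_X^{-1}$ and $\lambda=1$, then $X_\infty$ is a $\mathbb Q$-Fano variety.
\end{theorem}

In the weighted setting, the positivity condition in Theorem \ref{known} (2) plays the role of $S<n+1$.

\begin{theorem}\label{weighted}
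Let $\omega\in2\pi c_1(X)$ be a $(v,w)$-CSCK metric with $\Lambda^{-1}\leq v\leq\Lambda$ and $g(v,w)\geq\e v$. Then the conclusions of Theorem \ref{main}, and those of Theorem \ref{partial} for $L=K_X^{-1}$ and $\lambda=1$, hold with constants that also depend on $\Lambda$.
\end{theorem}

\subsection{Application to extremal metrics}
The Mabuchi constant $M_X$ of a Fano manifold is the maximum of $l_{\rm ext}-n$, where $l_{\rm ext}$ is the extremal affine function on the moment polytope. For an extremal metric in $2\pi c_1(X)$, the condition $M_X<1$ means $S<n+1$.

\begin{theorem}\label{extremal}
Let $X_i$ be $n$-dimensional Fano manifolds with $M_{X_i}<1$, and let $\omega_i\in2\pi c_1(X_i)$ be extremal metrics with Ricci potentials $\rho_i$. Then
\begin{equation}
|\rho_i|+|\partial\rho_i|+\mathrm{diam}(X_i,\omega_i)\leq C(n).
\end{equation}
After passing to a subsequence, the following hold.
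\begin{enumerate}
\item Suitable pluri-anticanonical embeddings $X_i\subset\mathbb P^N$ converge to a $\mathbb Q$-Fano variety $X_\infty$.
\item The $\omega_i$ converge in $C^\infty_{\rm loc}$ over $X_\infty^{\rm reg}$ to an extremal K\"ahler metric with $S<n+1$. This metric extends to a positive current with bounded potentials in $2\pi c_1(X_\infty)$.
\item The $(X_i,\omega_i)$ converge in the Gromov--Hausdorff sense to a compact metric space, which maps onto $X_\infty$ by a Lipschitz map.
\end{enumerate}
\end{theorem}

To our knowledge, this is the first compactness theorem of this kind for non-Einstein extremal metrics in arbitrary dimension that assumes no bound on the Ricci curvature, the Sobolev constant or the potentials. We do not prove that the map in (3) is injective. Nor do we obtain the endpoint exponent $p=n/(n-1)$, or smooth convergence in classes other than $2\pi c_1(X)$.

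\begin{orga}
Section \ref{sec:prelim} fixes notation and states the results we quote. Section \ref{sec:key} proves \eqref{intro-key} and the volume--capacity inequality. Section \ref{sec:proof} proves Theorem \ref{main} and its optimality. Section \ref{sec:partial} proves Theorems \ref{partial} and \ref{weighted}, and Section \ref{sec:ext} proves Theorem \ref{extremal}.
\end{orga}

\section{Preliminaries on Ricci potentials and pluripotential theory}\label{sec:prelim}

Let $(X,\omega)$ be a connected compact K\"ahler manifold of dimension $n$. We write $\Delta=\tr_\omega\ddb$ and, in a unitary frame, $\ip{\partial f,\partial h}=\sum_if_ih_{\bar i}$. For a bounded $\omega$-psh function $\phi$, put
\[
\omega_\phi:=\omega+\ddb\phi,\qquad\MA(\phi):=\omega_\phi^n\Big/\int_X\omega^n.
\]
Thus $\nu=\MA(0)$.

\subsection{Admissible metrics}
Suppose that $2\pi c_1(X)-[\omega]$ contains a smooth closed form $\theta\geq0$. When $\omega\in2\pi c_1(X)$ we take $\theta=0$. Define the Ricci potential $\rho$ and the probability measure $\mu$ by
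\begin{equation}\label{rho}
\Ric(\omega)=\omega+\theta+\ddb\rho,\qquad\mu=e^\rho\nu,\qquad\mu(X)=1.
\end{equation}
The volume form $\mu$ is a metric on $K_X^{-1}$ with curvature $\omega+\theta$. For a smooth function $v>0$ on $X$ with $\int_Xv\,d\nu=1$, put
\[
\rho_v:=\rho-\log v,\qquad\Delta_vf:=\Delta f+\re\ip{\partial\log v,\partial f}.
\]
For real functions $f,h$ we have
\begin{equation}\label{ibp}
\int_Xh\,(\Delta_vf)\,v\,d\nu=-\int_X\re\ip{\partial h,\partial f}\,v\,d\nu.
\end{equation}

\begin{definition}
We call $(X,\omega)$ \emph{$(\e,\Lambda)$-admissible} if there are $\theta$ and $v$ as above such that
\[
\Lambda^{-1}\leq v\leq\Lambda\qquad\text{and}\qquad\Delta_v\rho_v\leq1-\e.
\]
\end{definition}

\begin{lemma}\label{adm}
\begin{enumerate}
\item If $(X,\omega)\in\mathcal K(n,\e)$, then $(X,c\omega)$ is $(\e/2,1)$-admissible for some $c\in[1/2,1]$. If $\omega\in2\pi c_1(X)$, one can take $c=1$.
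\item A metric as in Theorem \ref{weighted} is $(\e,\Lambda)$-admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
For $v=1$, the trace of \eqref{rho} gives $\Delta\rho=S(\omega)-n-\tr_\omega\theta\leq S(\omega)-n$. This settles (1) when $\omega\in2\pi c_1(X)$. In general, choose $c<1$ so close to $1$ that $S(c\omega)=S(\omega)/c\leq n+1-\e/2$. The class $2\pi c_1(X)-c[\omega]$ is K\"ahler, so $\theta$ exists.

For (2) we follow the conventions of \cite[Section 2]{Nak26}. The metric $\omega$ is invariant under a compact torus with canonically normalized moment map $m$, and the weight $v=v(m)$ satisfies $\int_Xv\,d\nu=1$. The weighted scalar curvature is given by
\[
S_v(\omega)=\Delta_v\rho_v+n+\ip{(\log v)'(m),m}.
\]
Hence the equation $S_v(\omega)=w(m)$ reads $\Delta_v\rho_v=1-g(v,w)(m)/v(m)$.
\end{proof}

\subsection{Quoted results}
Since the curvature of $\mu$ is at least $\omega$, the Bochner--Kodaira formula shows that the first nonzero eigenvalue of $\overline\partial^*\overline\partial$ on $L^2(\mu)$ is at least $1$. Thus
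\begin{equation}\label{poincare}
\int_XF^2d\mu-\Bigl(\int_XF\,d\mu\Bigr)^2\leq\int_X|\partial F|^2d\mu
\end{equation}
for all $F\in C^\infty(X;\mathbb R)$. See \cite[Section 2.4]{Fut88} for $\theta=0$; a form $\theta\geq0$ only adds a nonnegative term.

The Monge-Amp\`ere energy of a bounded $\omega$-psh function is
\[
E(\phi):=\frac1{(n+1)\int_X\omega^n}\sum_{j=0}^n\int_X\phi\,\omega_\phi^j\wedge\omega^{n-j}.
\]
It satisfies
\begin{equation}\label{energy}
\int_X\phi\,\MA(\phi)\leq E(\phi)\leq\int_X\phi\,d\nu.
\end{equation}
The weak geodesic $(\phi_t)_{t\in[0,1]}$ from $0$ to $\phi$ is the upper envelope of all psh paths whose boundary values are at most $0$ and $\phi$. It is convex and uniformly Lipschitz in $t$, it attains these boundary values, and $E(\phi_t)=tE(\phi)$. See \cite{Ber15,GZ17}.

\begin{theorem}[\cite{Ber15}]\label{convex}
The function $t\mapsto-\log\int_Xe^{-\phi_t}d\mu$ is convex.
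\end{theorem}

The capacity of a Borel set $B\subset X$ is
\[
\Capa(B):=\sup\{\MA(\psi)(B)\mid\psi\text{ is $\omega$-psh},\ -1\leq\psi\leq0\}.
\]
For such $\psi$, for a bounded $\omega$-psh function $u$, and for $r\in\mathbb R$ and $s\in(0,1]$, we have
\[
\{u<r-s\}\subset\{u<r+s\psi\}\subset\{u<r\},\qquad s^n\MA(\psi)\leq\MA(s\psi).
\]
The comparison principle therefore gives the standard inequality \cite{EGZ09}
\begin{equation}\label{comparison}
s^n\Capa(\{u<r-s\})\leq\MA(u)(\{u<r\}).
\end{equation}

Finally, we need the partial $C^0$ estimate under positive Ricci curvature. The diameter and volume hypotheses of \cite{LS22} hold in this case, by Myers' theorem and $L^n\geq1$.

\begin{theorem}[\cite{LS22}, extending \cite{DS14}]\label{LS}
Given $n$ and $t>0$, there are $k\in\mathbb N$ and $b>0$ with the following property. Let $(L,h')$ be a Hermitian line bundle on an $n$-dimensional compact manifold, whose curvature form $\omega'$ is K\"ahler with $\Ric(\omega')\geq t\omega'$. Then $L^k$ is very ample and $b\leq B_k(h')\leq b^{-1}$. Every sequence of such manifolds, embedded by orthonormal bases, has a subsequence that lies in a fixed $\mathbb P^N$ and converges as cycles to a normal projective variety, with multiplicity one.
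\end{theorem}

\section{A volume--capacity inequality}\label{sec:key}

In this section and the next, $(X,\omega)$ is $(\e,\Lambda)$-admissible. The letters $C$ and $c$ denote positive constants that depend only on $n,\e,\Lambda$ and the exponents involved. They may change from line to line.

\subsection{An integral estimate for the Ricci potential}

\begin{proposition}\label{key}
For every $f\in C^\infty(X;\mathbb R)$,
\begin{equation}\label{key-eq}
\int_X(1-\Delta_v\rho_v)f^2e^{-\rho_v}v\,d\nu\leq\int_X|\partial f|^2e^{-\rho_v}v\,d\nu+\Bigl(\int_Xfv\,d\nu\Bigr)^2.
\end{equation}
In particular,
\begin{equation}\label{A}
\int_Xe^{-\rho}d\nu\leq A:=\Lambda^2/\e.
\end{equation}
\end{proposition}

\begin{proof}
Put $F:=fe^{-\rho_v}$. Since $\mu=e^{\rho_v}v\nu$, we have
\[
\int_XF\,d\mu=\int_Xfv\,d\nu,\qquad\int_XF^2d\mu=\int_Xf^2e^{-\rho_v}v\,d\nu.
\]
Using \eqref{ibp} with $h=f^2e^{-\rho_v}$, we also find
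\begin{align*}
\int_X|\partial F|^2d\mu
&=\int_X\bigl(|\partial f|^2-2f\re\ip{\partial f,\partial\rho_v}+f^2|\partial\rho_v|^2\bigr)e^{-\rho_v}v\,d\nu\\
&=\int_X\bigl(|\partial f|^2+f^2\Delta_v\rho_v\bigr)e^{-\rho_v}v\,d\nu.
\end{align*}
Thus \eqref{poincare} is exactly \eqref{key-eq}. For $f=1$ we obtain $\e\int_Xe^{-\rho}v^2d\nu\leq1$, which gives \eqref{A}.
\end{proof}

The proof of \eqref{key-eq} does not use admissibility. The case $f=v=1$ and $\theta=0$ is \eqref{intro-key}.

\subsection{Geodesics and capacities}

\begin{proposition}\label{MT}
Let $T>0$, and let $\phi$ be $\omega$-psh with $0\leq\phi\leq T$. Then
\[
\int_Xe^{-\phi}d\mu\leq\exp\Bigl(-\frac{E(\phi)^2}{AT}\Bigr).
\]
\end{proposition}

\begin{proof}
Let $(\phi_t)$ be the weak geodesic from $0$ to $\phi$. The zero path is a competitor in the envelope, so $\phi_t\geq0$. By convexity, $\phi_t\leq t\phi$, and $\phi_t/t$ decreases as $t\downarrow0$ to a function $a$ with $0\leq a\leq T$.

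By \eqref{energy}, $tE(\phi)=E(\phi_t)\leq\int_X\phi_t\,d\nu$. Hence
\[
0\leq E(\phi)\leq\int_Xa\,d\nu.
\]
The convex function in Theorem \ref{convex} vanishes at $t=0$, where its right derivative is $\int_Xa\,d\mu$ by dominated convergence. Hence
\[
-\log\int_Xe^{-\phi}d\mu\geq\int_Xa\,d\mu.
\]
Finally, the Cauchy--Schwarz inequality and \eqref{A} give
\[
\Bigl(\int_Xa\,d\nu\Bigr)^2\leq\int_Xa^2d\mu\int_Xe^{-\rho}d\nu\leq AT\int_Xa\,d\mu.
\]
The three inequalities prove the claim.
\end{proof}

\begin{proposition}\label{volcap}
For each $N\geq1$ there is $C$ such that every Borel set $B$ satisfies
\[
\mu(B)+\nu(B)\leq C\,\Capa(B)^N.
\]
\end{proposition}

\begin{proof}
By inner regularity we may assume that $B$ is compact. We may also assume $0<\Capa(B)\leq1/2$, since sets of zero capacity have measure zero. Put $T:=(2\Capa(B))^{-1/n}\geq1$. Let $\phi$ be the upper semicontinuous regularization of
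\[
\sup\{\psi\mid\psi\text{ is $\omega$-psh},\ \psi\leq T\text{ on }X,\ \psi\leq0\text{ on }B\}.
\]
Then $\phi$ is $\omega$-psh and $0\leq\phi\leq T$. By Bedford--Taylor theory \cite{GZ17}, $\phi=0$ on $B$ outside a pluripolar set, and $\MA(\phi)$ vanishes on $\{\phi<T\}\setminus B$.

Since $T\geq1$, we have $\MA(\phi)\leq T^n\MA(\phi/T)$. Therefore $\MA(\phi)(B)\leq T^n\Capa(B)=1/2$, and $\MA(\phi)(\{\phi=T\})\geq1/2$. By \eqref{energy}, $E(\phi)\geq T/2$. Proposition \ref{MT} now gives
\[
\mu(B)\leq\int_Xe^{-\phi}d\mu\leq\exp\Bigl(-\frac{(2\Capa(B))^{-1/n}}{4A}\Bigr).
\]
The right-hand side is at most a constant times any given power of $\Capa(B)$. Moreover, $\nu(B)^2\leq A\mu(B)$ by the Cauchy--Schwarz inequality and \eqref{A}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

Multiplying $\omega$ by a factor in $[1/2,1]$ changes only the constants in Theorem \ref{main}. By Lemma \ref{adm}, it therefore suffices to prove (1)--(4) for $(\e,\Lambda)$-admissible metrics.

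\subsection{The Sobolev inequality}

\begin{lemma}\label{linfty}
Let $u$ be smooth and $\omega$-psh, with $\MA(u)(B)\leq K\Capa(B)^2$ for all Borel sets $B$. If $\MA(u)(\{u<r_0\})\leq4^{-n}K^{-1}$, then $u\geq r_0-2$.
\end{lemma}

\begin{proof}
Put $r_{j+1}:=r_j-2^{-j}$ and $b_j:=\MA(u)(\{u<r_j\})$. By \eqref{comparison}, $b_{j+1}\leq K4^{nj}b_j^2$. Induction gives $b_j\leq4^{-n(j+1)}K^{-1}$, so $\MA(u)(\{u<r_0-2\})=0$. By \eqref{comparison} again, the open set $\{u<r_0-2-s\}$ has zero capacity for every $s\in(0,1]$. Hence it is empty.
\end{proof}

\begin{proposition}\label{sobolev}
For every Lipschitz function $f$ on $X$,
\begin{equation}\label{sob}
\|f\|_{2p}^2\leq C\bigl(\|\partial f\|_2^2+\|f\|_2^2\bigr).
\end{equation}
\end{proposition}

\begin{proof}
Note that $p'>n$. Let $h\geq0$ be smooth with $\|h\|_{p'}\leq1$. By the Aubin--Yau theorem \cite{Yau78}, there is a K\"ahler potential $u$ with
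\[
\MA(u)=e^u(1+h^n)\,\nu.
\]
The maximum principle gives $u\leq0$. By H\"older's inequality and Proposition \ref{volcap},
\[
\MA(u)(B)\leq2\nu(B)^{1-n/p'}\leq C\Capa(B)^2.
\]
Also $\MA(u)(\{u<r\})\leq2e^r$ for every $r$. Lemma \ref{linfty} then gives $u\geq-C$. The arithmetic--geometric mean inequality yields
\[
e^u(n+\Delta u)\geq ne^{u+u/n}(1+h^n)^{1/n}\geq ch.
\]
Multiplying by $f^2$ and integrating by parts, we obtain
\begin{align*}
c\int_Xhf^2d\nu
&\leq\int_Xe^u\bigl(nf^2-f^2|\partial u|^2-2f\re\ip{\partial f,\partial u}\bigr)d\nu\\
&\leq\int_X\bigl(nf^2+|\partial f|^2\bigr)d\nu.
\end{align*}
The supremum of $\int_Xhf^2d\nu$ over all such $h$ is $\|f\|_{2p}^2$.
\end{proof}

\begin{lemma}\label{moser}
Let $U\geq0$ be a Lipschitz function that satisfies $\Delta U\geq-KU$ or $\Delta_vU\geq-KU$ weakly. Then $\sup U\leq C\|U\|_1$, where $C$ depends only on $K,\Lambda,p$ and the constant in \eqref{sob}.
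\end{lemma}

\begin{proof}
This is Moser's iteration. Test the inequality against $U^{r-1}$ for $r\geq2$, and apply \eqref{sob} to $U^{r/2}$. This gives $\|U\|_{pr}^r\leq Cr\|U\|_r^r$. Iterating over $r=2p^j$, we get
\[
\sup U\leq C\|U\|_2\leq C(\sup U)^{1/2}\|U\|_1^{1/2}.\qedhere
\]
\end{proof}

We have $\Delta_ve^{-\rho_v}=e^{-\rho_v}(|\partial\rho_v|^2-\Delta_v\rho_v)\geq-e^{-\rho_v}$. Lemma \ref{moser} and \eqref{A} therefore give
\begin{equation}\label{rho-lower}
\rho\geq-C,\qquad\text{and hence}\qquad\nu\leq C\mu.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main} (1)]
First let $\int_Xfv\,d\nu=0$. By \eqref{key-eq} and \eqref{rho-lower},
\[
\int_Xf^2e^{-\rho}d\nu\leq C\|\partial f\|_2^2.
\]
Since $\mu(X)=1$, we have $\nu(\{\rho>K\})\leq e^{-K}$ for every $K$. Splitting $X$ into $\{\rho\leq K\}$ and $\{\rho>K\}$, we get
\[
\|f\|_2^2\leq Ce^K\|\partial f\|_2^2+e^{-K/p'}\|f\|_{2p}^2.
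\]
Insert this in \eqref{sob} and take $K$ large. This gives $\|f\|_{2p}\leq C\|\partial f\|_2$. The general case follows because $\|f-\int_Xf\,d\nu\|_{2p}\leq2\|f-a\|_{2p}$ for every constant $a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (2)]
For $r\leq1$, apply \eqref{sob} to $f=\max(r-d(x,\cdot),0)$. This gives
\[
\nu(B(x,r))\geq cr^2\,\nu(B(x,r/2))^{1/p}.
\]
Iterate this inequality. Since $X$ is a manifold, $\nu(B(x,2^{-j}r))^{p^{-j}}\to1$ as $j\to\infty$. Therefore
\[
\nu(B(x,r))\geq\prod_{j\geq0}\bigl(c\,4^{-j}r^2\bigr)^{p^{-j}}\geq c\,r^{2p'}.
\]
This bounds the number of disjoint balls of each radius. The diameter bound follows by placing unit balls along a minimizing geodesic. Precompactness follows from Gromov's criterion.
\end{proof}

\subsection{Exponential integrability and positive Ricci curvature}
By \eqref{rho-lower}, the next proposition implies Theorem \ref{main} (3).

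\begin{proposition}\label{skoda}
There are $C>0$ and $\alpha\in(0,1)$ such that $\int_Xe^{-\alpha\psi}d\mu\leq C$ for every $\omega$-psh function $\psi$ with $\sup\psi=0$.
\end{proposition}

\begin{proof}
Every $\omega$-psh function is a decreasing limit of smooth ones \cite{GZ17}, so we may assume that $\psi$ is smooth. For $T>0$, put $\phi:=\max(\psi+T,0)$. It is $\omega$-psh and $0\leq\phi\leq T$.

Since $\Delta(\phi+1)\geq-n(\phi+1)$, Lemma \ref{moser} gives $T+1\leq C_1(1+\int_X\phi\,d\nu)$ for a uniform constant $C_1$. All terms in the definition of $E(\phi)$ are nonnegative. Thus, for $T\geq2C_1$,
\[
E(\phi)\geq\frac1{n+1}\int_X\phi\,d\nu\geq\frac T{2(n+1)C_1}.
\]
Proposition \ref{MT} gives
\[
\mu(\{\psi\leq-T\})\leq\int_Xe^{-\phi}d\mu\leq e^{-cT}\qquad(T\geq2C_1).
\]
Any $\alpha<\min(c,1)$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (4)]
Let $\alpha$ be as in Proposition \ref{skoda}. Consider Aubin's continuity path
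\begin{equation}\label{aubin}
\MA(u)=e^{-tu}\mu,\qquad0\leq t\leq\alpha/2.
\end{equation}
A solution satisfies
\[
\Ric(\omega_u)=t\omega_u+(1-t)\omega+\theta>t\omega_u.
\]
By the usual continuity argument \cite{Yau78,Tia87}, equation \eqref{aubin} is solvable on the whole interval once the oscillation of its solutions is bounded.

Let $u$ be a solution and put $\psi:=u-\sup u$. Then
\[
\MA(\psi)=\frac{e^{-t\psi}\mu}{\int_Xe^{-t\psi}d\mu}\leq e^{-\alpha\psi/2}\mu.
\]
By the Cauchy--Schwarz inequality and Proposition \ref{skoda}, $\MA(\psi)(B)\leq C\mu(B)^{1/2}$. Propositions \ref{volcap} and \ref{skoda} then give
\[
\MA(\psi)(B)\leq C\Capa(B)^2,\qquad\MA(\psi)(\{\psi<-r\})\leq Ce^{-\alpha r/2}.
\]
Hence $\psi\geq-C$ by Lemma \ref{linfty}. Take $\omega':=\omega_\psi$ at $t=\alpha/2$, and replace $\alpha$ by $\alpha/2$.
\end{proof}

\subsection{Optimality of the bound $n+1$}

\begin{proposition}\label{sharp}
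Let $X=\mathbb P^1\times\mathbb P^{n-1}$.
\begin{enumerate}
\item There are K\"ahler metrics in $2\pi c_1(X)$ with $S\leq n+1$ whose first nonzero eigenvalue is arbitrarily small.
\item For each $\delta>0$, there are K\"ahler metrics in $2\pi c_1(X)$ with $S\leq n+1+\delta$ and arbitrarily large diameter.
\end{enumerate}
\end{proposition}

\begin{proof}
Taking the product with the K\"ahler-Einstein metric of $\mathbb P^{n-1}$ adds $n-1$ to $S$. So we may assume $n=1$.

Let $\tau$ be smooth on $[-1,1]$ and positive inside, with $\tau(\pm1)=0$ and $\tau'(\pm1)=\mp1$. Then $dx^2/(2\tau)+2\tau\,dt^2$, with $t\in\mathbb R/2\pi\mathbb Z$, is a K\"ahler metric in $2\pi c_1(\mathbb P^1)$. Its scalar curvature is $S=-\tau''$.

For $a\in[0,1/2)$, put
\[
\tau_0(x):=\frac{\max(|x|-a,0)\,(1-|x|)}{1-a},\qquad\chi_0(x):=\tau_0(x)+\frac{x^2}{1-a}.
\]
The function $\chi_0$ is convex, and it is affine on $\{x\geq a\}$ and on $\{x\leq-a\}$. For small $\eta>0$, let $\chi_\eta$ be its convolution with an even mollifier that is positive exactly on $(-\eta,\eta)$. Then $\chi_\eta>\chi_0$ for $|x|<a+\eta$, and $\chi_\eta=\chi_0$ elsewhere. Hence $\tau_\eta:=\chi_\eta-x^2/(1-a)$ defines a metric with $S\leq2/(1-a)$.

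If $a>0$, then $\tau_\eta\to0$ on $[-a,a]$ as $\eta\to0$, so the diameter tends to infinity. This proves (2).

If $a=0$, then $I_\eta:=\int_{-1/2}^{1/2}dx/\tau_\eta\to\infty$. Let $f$ be the odd function with $f'=1/(I_\eta\tau_\eta)$ for $|x|<1/2$ and $f'=0$ elsewhere. It has mean zero and equals $\pm1/2$ on half of the volume, while $\int\tau_\eta f'^2dx=1/I_\eta\to0$. This proves (1).
\end{proof}

\section{The partial $C^0$ estimate and algebraic limits}\label{sec:partial}

We prove Theorems \ref{partial} and \ref{weighted} together. By Lemma \ref{adm} and Section \ref{sec:proof}, the conclusions of Theorem \ref{main} hold in both cases. Constants may now also depend on $\lambda$.

\subsection{Comparison of Bergman functions}
Let $\omega'=\omega+\ddb u$ be as in Theorem \ref{main} (4). The metric $h':=he^{-u/\lambda}$ has curvature form $\omega'/\lambda$, and $\Ric(\omega'/\lambda)\geq\alpha\lambda\,(\omega'/\lambda)$. Let $k$ and $b$ be given by Theorem \ref{LS} with $t=\alpha\lambda$.

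Let $\|\cdot\|$ and $\|\cdot\|'$ be the $L^2$ norms on $H^0(X,L^k)$ defined by $h$ and $h'$. The upper bound for $B_k(h')$ gives
\[
\|s\|'^2\leq\sup|s|^2_{h'^k}\leq b^{-1}\|s\|'^2.
\]
Since $\Delta|s|^2_{h^k}\geq-(nk/\lambda)|s|^2_{h^k}$, Lemma \ref{moser} gives
\[
\|s\|^2\leq\sup|s|^2_{h^k}\leq C\|s\|^2.
\]
The metrics $h^k$ and $h'^k$ are uniformly equivalent because $|u|\leq C$. Hence so are the two $L^2$ norms. From
\[
B_k(h)(x)=\sup_{s\neq0}\frac{|s(x)|^2_{h^k}}{\|s\|^2}
\]
we conclude that $C^{-1}\leq B_k(h)\leq C$.

Orthonormal bases for the two norms differ by matrices in a fixed compact subset of the general linear group. The convergence to a normal variety therefore follows from Theorem \ref{LS}.

\subsection{The limit is $\mathbb Q$-Fano}\label{sec:qfano}
Now let $L=K_X^{-1}$ and $\lambda=1$, so that $\theta=0$. Let $X_i\subset\mathbb P^N$ converge to $X_\infty$. The limit has multiplicity one, so near each point of $X_\infty^{\rm reg}$ the $X_i$ are holomorphic graphs that converge smoothly.

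Put $\chi:=\frac1k\ddb\log|Z|^2$ on $\mathbb P^N$. On $X_i$ we have
\begin{equation}\label{phi}
\omega_i=\chi+\ddb\phi_i,\qquad\phi_i:=-\tfrac1k\log B_k(h_i),\qquad|\phi_i|\leq C.
\end{equation}
Let $\Theta_i$ be a nowhere vanishing holomorphic section of $K_{X_i}^k\otimes\mathcal O(1)$. With the Fubini--Study metric, it defines a volume form $\mu_i^{\rm FS}=|\Theta_i|^{2/k}$ whose curvature is $\chi$. We scale $\Theta_i$ so that $\mu_i^{\rm FS}$ has mass one. The measure $\mu_i$ of \eqref{rho} has curvature $\omega_i$, so
\begin{equation}\label{mu}
\mu_i=c_ie^{-\phi_i}\mu_i^{\rm FS},\qquad C^{-1}\leq c_i\leq C.
\end{equation}
By the mean value inequality and Montel's theorem, a subsequence of $\Theta_i$ converges locally uniformly over $X_\infty^{\rm reg}$ to a holomorphic section $\Theta_\infty$.

We claim that $\Theta_\infty\not\equiv0$. Choose a homogeneous polynomial $P$ of degree $d\geq1$ that vanishes on the singular locus of $X_\infty$ but not on all of $X_\infty$. Put
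\[
\psi:=\frac1{kd}\log\frac{|P|^2}{|Z|^{2d}}.
\]
For large $i$, the function $\psi-\phi_i$ is $\omega_i$-psh on $X_i$ and its supremum is uniformly bounded. By Proposition \ref{skoda}, there is $T$ such that $\mu_i(\{\psi\geq-T\})\geq1/2$ for all large $i$. The set $X_\infty\cap\{\psi\geq-T\}$ is a compact subset of $X_\infty^{\rm reg}$, so \eqref{mu} proves the claim.

Since $X_\infty^{\rm reg}$ i\-s connected, Hurwitz's theorem shows that $\Theta_\infty$ vanishes nowhere. By normality, $-kK_{X_\infty}$ is Cartier and corresponds to $\mathcal O(1)$. By Fatou's lemma, $|\Theta_\infty|^{2/k}$ has finite mass. This is equivalent to $X_\infty$ having klt singularities \cite[Lemma 6.4]{EGZ09}. The proofs of Theorems \ref{partial} and \ref{weighted} are complete. \qed

\section{Compact limits of extremal metrics}\label{sec:ext}

\subsection{The Mabuchi constant}

\begin{lemma}\label{finite}
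In each dimension, $M_X$ takes only finitely many values. If $M_X<1$, then $l_{\rm ext}\geq0$ on the moment polytope.
\end{lemma}

\begin{proof}
Let $T$ be a maximal torus of $\mathrm{Aut}(X)$, lifted canonically to $K_X^{-1}$. Let $\mathrm{DH}$ be its Duistermaat--Heckman probability measure. The function $g:=n+1-l_{\rm ext}$ is the unique affine function with $\int lg\,d\mathrm{DH}=l(0)$ for all affine $l$ \cite[Section 3.1]{Nak26}. Thus $M_X$ depends only on the characters of the $T$-modules $H^0(X,K_X^{-m})$.

Fano $n$-folds form a bounded family \cite{KMM92}. So they are all embedded by one power of $K_X^{-1}$, with finitely many Hilbert polynomials. In a basis of eigenvectors, $T$ is the identity component of the stabilizer of the Hilbert point of $X$ in the diagonal torus. Only finitely many such stabilizers occur. For each of them, the invariant pluri-anticanonically embedded Fano manifolds form finitely many connected families. In each family the characters are constant, by Kodaira vanishing. This proves the first claim.

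The measure $\mathrm{DH}$ is a linear image of the uniform measure on an $n$-dimensional convex body \cite{Oko96}. A nonnegative affine function on such a body is at most $n+1$ times its mean. If $M_X<1$, then $g$ is positive with mean $1$, so $g\leq n+1$.
\end{proof}

Let $\omega\in2\pi c_1(X)$ be extremal with $M_X<1$. By Lemma \ref{finite},
\begin{equation}
0\leq S\leq n+1-\e
\end{equation}
for some $\e=\e(n)>0$. All the results above therefore apply, with constants depending only on $n$. Since $\Delta\rho=S-n\geq-n$, we have $\Delta e^\rho\geq-ne^\rho$. Lemma \ref{moser} and \eqref{rho-lower} give
\begin{equation}\label{rho-bound}
|\rho|\leq C.
\end{equation}

\subsection{Gradient and Laplacian estimates}
Embed $X$ as in Theorem \ref{partial}, and write $\omega=\chi+\ddb\phi$ as in \eqref{phi}.

\begin{proposition}\label{grad}
We have $|\partial\rho|\leq C$ and $\omega\geq c\,\chi$ on $X$.
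\end{proposition}

\begin{proof}
Put $q:=|\partial\rho|^2$ and $y:=\ip{\partial\rho,\partial S}$. The $(1,0)$-gradient of $S$ is holomorphic. Together with \eqref{rho}, this shows that $\Delta S+y+S$ is a holomorphic function. Integrating against $\mu$, we find
\begin{equation}\label{eigen}
\Delta S+y+S=S_0:=\int_XS\,d\mu\in[0,n+1].
\end{equation}
In particular $y$ is real. Bochner's formula, with $R_{i\bar j}=\delta_{ij}+\rho_{i\bar j}$ and $\Delta\rho=S-n$, reads
\[
\Delta q=|\rho_{ij}|^2+|\rho_{i\bar j}|^2+2y+q+\rho_{i\bar j}\rho_{\bar i}\rho_j.
\]
Following Chen--Cheng \cite{CC21}, we multiply $q$ by $e^{-\rho/2}$ to cancel the last term. Indeed,
\[
\re\ip{\partial q,\partial\rho}=\re(\rho_{ij}\rho_{\bar i}\rho_{\bar j})+\rho_{i\bar j}\rho_{\bar i}\rho_j,
\]
and therefore
\begin{align*}
e^{\rho/2}\Delta(e^{-\rho/2}q)
&=\Delta q-\re\ip{\partial q,\partial\rho}+q\bigl(\tfrac14q-\tfrac12\Delta\rho\bigr)\\
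&=\bigl|\rho_{ij}-\tfrac12\rho_i\rho_j\bigr|^2+|\rho_{i\bar j}|^2+2y+q\bigl(1-\tfrac12\Delta\rho\bigr).
\end{align*}
By \eqref{eigen},
\[
e^{\rho/2}\Delta(e^{-\rho/2}S)=-2y+S_0-S+S\bigl(\tfrac14q-\tfrac12\Delta\rho\bigr).
\]
The terms in $y$ cancel in the sum. Put $Q:=e^{-\rho/2}(q+S)\geq0$. Using $0\leq S\leq n+1$ and $\Delta\rho\leq1$, we obtain
\begin{equation}\label{Q}
e^{\rho/2}\Delta Q\geq|\rho_{i\bar j}|^2+\tfrac12q-\tfrac32(n+1).
\end{equation}
At a maximum point of $Q$ we thus have $q\leq3(n+1)$. By \eqref{rho-bound}, $Q$ and $q$ are uniformly bounded on $X$.

Now put $\tau:=\tr_\omega\chi$. The bisectional curvature of $(\mathbb P^N,\chi)$ is bounded above, and $\Ric(\omega)\geq-|\rho_{i\bar j}|\,\omega$. The Chern--Lu inequality \cite{Lu68} gives
\[
\Delta\log\tau\geq-|\rho_{i\bar j}|-C_0\tau
\]
for a uniform constant $C_0$. Since $\Delta\phi=n-\tau$, it follows from \eqref{Q} and \eqref{rho-bound} that
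\[
\Delta\bigl(\log\tau-(C_0+1)\phi+Q\bigr)\geq\tau+c|\rho_{i\bar j}|^2-|\rho_{i\bar j}|-C\geq\tau-C.
\]
The functions $\phi$ and $Q$ are uniformly bounded. So the maximum principle gives $\tau\leq C$.
\end{proof}

\subsection{Proof of Theorem \ref{extremal}}
The uniform bounds follow from \eqref{rho-bound}, Proposition \ref{grad} and Theorem \ref{main}. Part (1) follows from Theorem \ref{partial}.

For (2), work in a small coordinate ball of $X_\infty^{\rm reg}$, over which the $X_i$ are smoothly converging graphs. The volume $V=\int_{X_i}\omega_i^n$ is constant along the subsequence. By \eqref{mu},
\begin{equation}\label{MAeq}
(\chi+\ddb\phi_i)^n=Vc_i\,e^{-\rho_i-\phi_i}\mu_i^{\rm FS}.
\end{equation}
By Section \ref{sec:qfano}, $\mu_i^{\rm FS}$ converges smoothly on this ball to a positive volume form. Hence $\omega_i^n\leq C\chi^n$ there, where constants now depend on the ball. Together with $\omega_i\geq c\chi$, this shows that $\omega_i$ and $\chi$ are locally uniformly equivalent.

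It follows that $\phi_i$ is locally bounded in $C^{1,\gamma}$ for every $\gamma<1$, and that $\rho_i$ is locally uniformly Lipschitz. The right-hand side of \eqref{MAeq} is therefore bounded in a H\"older space and bounded away from zero. For such equations, a Laplacian bound implies an interior $C^{2,\gamma}$ bound for some $\gamma>0$ \cite{Wan12}.

Equation \eqref{eigen} is now a uniformly elliptic equation for the bounded function $S(\omega_i)$, with H\"older leading coefficients and bounded lower-order coefficients. So $S(\omega_i)$ is locally bounded in $C^{1,\gamma}$. Applying Schauder estimates in turn to $\Delta\rho_i=S(\omega_i)-n$, to \eqref{MAeq} and to \eqref{eigen}, we bound all derivatives of $\phi_i$ locally.

A subsequence of $\phi_i$ thus converges in $C^\infty_{\rm loc}$ to a bounded function $\phi_\infty$ on $X_\infty^{\rm reg}$. The form $\chi+\ddb\phi_\infty$ is K\"ahler. Its scalar curvature is at most $n+1-\e$ and has holomorphic gradient, since both properties pass to smooth limits. As $X_\infty$ is normal, $\phi_\infty$ extends to a bounded $\chi$-psh function on $X_\infty$. This proves (2).

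For (3), Theorem \ref{main} (2) gives a subsequence converging in the Gromov--Hausdorff sense. By Proposition \ref{grad}, the embeddings $(X_i,\omega_i)\to(\mathbb P^N,\chi)$ are uniformly Lipschitz. Their images converge to $X_\infty$ in the Hausdorff distance. By the Arzel\`a--Ascoli theorem, they subconverge to a Lipschitz map onto $X_\infty$. \qed

\end{document}
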